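\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\real{{\mathbb R}}
\def\integer{{\mathbb Z}}
\def\torus{{\mathbb T}}
\def\EE{{\mathbb E}}
\def\DD{{\mathcal D}}
\def\HH{{\mathcal H}}
\def\KK{{\mathcal K}}
\def\LL{{\mathcal L}}
\def\QQ{{\mathcal Q}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\tr{\operatorname{tr}}

\begin{document}
\title[Anisotropic Sobolev spaces and exponential mixing]
{Anisotropic Sobolev spaces and exponentially mixing flows:
three-manifolds and spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed orientable three-manifold carries a $C^\infty$
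volume preserving flow which mixes exponentially. So do all spheres and
tori of dimension at least three, and the closed ball in $\real^3$.
The flows are smooth compactifications of random extensions of a
pseudo-Anosov map. We study their transfer operators on anisotropic
Sobolev spaces adapted to the linear foliations of this map.
\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a compact connected $C^\infty$ manifold with a smooth
probability volume $\mu$. Let $X$ be a $C^\infty$ vector field (tangent to
$\partial N$, if $N$ has a boundary) whose flow $\phi_t$ preserves $\mu$.
The flow is \emph{exponentially mixing} if for each $\alpha\in(0,1)$ there
are $C,c>0$ with
\begin{equation}\label{mix}
\Bigl|\int\Psi\cdot\overline\Phi\circ\phi_t\,d\mu
-\int\Psi\,d\mu\int\overline\Phi\,d\mu\Bigr|
\le Ce^{-ct}\|\Phi\|_{C^\alpha}\|\Psi\|_{C^\alpha}\,,\quad t\ge0\,.
\end{equation}
We ask which manifolds carry such a flow.

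If no rate is required, the topology of $N$ plays no role. Every compact
manifold of dimension at least two has a smooth volume preserving Bernoulli
diffeomorphism \cite{Ka,BFK}, and in dimension at least three it has a
Bernoulli flow \cite{HPT}. These constructions slow the dynamics down near
an exceptional set, which is what prevents fast mixing. On surfaces they
give polynomial rates \cite{PSS}. Exponential rates are known for many
Anosov flows, starting with Dolgopyat \cite{Do1}, and Tsujii and Zhang
\cite{TZ} obtained them for all mixing $C^\infty$ Anosov flows in dimension
three. But a three-manifold with an Anosov flow has a fundamental group of
exponential growth \cite{PT}.

The same question arises in fluid mechanics, where one looks for regular
incompressible velocity fields which mix passive scalars exponentially.
Elgindi, Liss and Mattingly \cite{ELM} found a time-periodic Lipschitz
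example on $\torus^2$. The work closest to ours is that of Jiang and Zhang
\cite{JZ}, who recently constructed a smooth autonomous example on
$\torus^3$ by transferring the theorem of \cite{TZ} from an Anosov flow. To
our knowledge, no exponentially mixing smooth volume preserving flow, or
even diffeomorphism, was known on a sphere.

\medskip

Let $M$ be any closed connected orientable three-manifold, and let $M_0$ be
$M$ with an open ball removed. We consider the following manifolds $N$:
\begin{enumerate}
\item[(a)] $M\times F$, where $F$ is a homogeneous space (possibly a point)
of a compact connected Lie group $G$;
\item[(b)] $\partial(M_0\times D^{k+1})$, where $k\ge1$ and $D^{k+1}$ is the
closed unit ball;
\item[(c)] $M_0$.
\end{enumerate}
Our main result (Theorem~\ref{main}) says that \emph{every smooth
probability volume on each of these manifolds is preserved by an
exponentially mixing $C^\infty$ flow.} Case (a) contains all closed
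orientable three-manifolds and all tori $\torus^d$ with $d\ge3$. For
$M=S^3$, case (b) is the standard sphere $S^{k+3}$, and case (c) is the
closed ball in $\real^3$. The time-one maps are exponentially mixing
diffeomorphisms isotopic to the identity. The proof also gives
$\|\Phi\circ\phi_{-t}\|_{H^{-1}}\le Ce^{-ct}\|\Phi\|_{H^1}$ for $\Phi$ of
mean zero.

\medskip

The geometric part of the proof is in the appendix. We realise $M$ as a
compactification of the suspension of a pseudo-Anosov map, without slowing
anything down. The tools are the universality of the figure-eight knot
\cite{HLM}, and polar blow-ups in the style of Fried \cite{Fr} and
Katok--Lewis \cite{KL}. The principle of inheriting mixing from a hyperbolic
flow on another manifold is already that of \cite{JZ}. We claim no priority
for it, nor for the local model (\ref{neck}). For $N=S^3$ one could finish
by quoting \cite{TZ}. This is not possible in general, since our base map has
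conical singularities, and in dimension $d\ge4$ there are neutral fibres.

The analytic part rests on an idea of Baladi \cite{Ba}. When the dynamical
foliations are smooth, one can write down a Sobolev weight, of positive order
along one of them and of negative order across it, which the dynamics
decreases outside a bounded set of frequencies. We use a Haar version of such
a weight, which tolerates the singularities (see \cite{BG} for a related use
of the spaces of \cite{Ba}). The resulting Lasota--Yorke inequality reduces a
transfer operator twisted at frequency $B$ to a matrix whose size is a power
of $B$. As in \cite{Do1,Do2}, we then need cancellations at times of order
$\log B$. We get them, with an arbitrarily large power saving, by averaging
over a random smooth perturbation. (Generic and random roof functions were
used for expanding maps by Tsujii \cite{Ts} and Gossart \cite{Go}.) No
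regularity of the strong foliations of the flow is needed.

\smallskip

Three questions are left open.

\begin{remark}[Other manifolds]
We do not treat non-orientable three-manifolds, nor general manifolds of
dimension at least four. We know of no topological obstruction to
(\ref{mix}) in dimension at least three.
\end{remark}

\begin{remark}[Surfaces]
Our compactification collapses circles which run in the direction of the
flow. It says nothing about diffeomorphisms of $S^2$, or about time-periodic
flows on $\torus^2$.
\end{remark}

\begin{remark}[Zeros]
Our vector fields on three-manifolds have zeros, joined by heteroclinic
orbits. Is there a nowhere vanishing example on $S^3$?
\end{remark}

\section{Constructing exponentially mixing flows}

\subsection{Preliminaries}\label{prel}
From now on $N$ is as in (a), (b) or (c). In case (b) we put $G=SO(k+1)$ and
$F=S^k$. In case (c), $G$ and $F$ are points. The invariant probability
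measures on $G$ and $F$ are written $dh$ and $d\xi$.

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on
$\torus^2$, and let $\lambda>1$ be its leading eigenvalue. A finite covering
$Y$ of $\torus^2\setminus\{0\}$, connected or not, has a flat metric and a
normalised area $dy$. Write $\delta(y)$ for the distance from the projection
of $y$ to $0$. If $T:Y\to Y$ is a diffeomorphism lifting $A$, let $Y_T$ be the
quotient of $Y\times[0,1]$ by $(y,1)\sim(Ty,0)$, with second coordinate $u$.
The following is proved in the appendix.

\begin{proposition}[Smooth models]\label{model}
There exist $Y$ and $T$ as above, with $T$ ergodic for $dy$, together with
\begin{itemize}
\item a smooth action of $G$ on $N$ preserving a smooth volume $\Omega$;
\item a smooth $G$-invariant vector field $X_0$ on $N$, tangent to
$\partial N$, which preserves $\Omega$;
\item an equivariant diffeomorphism $\iota$ from $Y_T\times F$ onto an open
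subset of $N$ of full measure, sending $\partial_u$ to $X_0$ and
$dy\,du\,d\xi$ to $\Omega$.
\end{itemize}
For each $i\ge1$ there is $C_i\ge1$ such that the derivatives of order at most
$i$ of $\iota$ at $(y,u,\xi)$, and of $\iota^{-1}$ at $\iota(y,u,\xi)$, are
bounded by $C_i\delta(y)^{-C_i}$.
\end{proposition}

Take an Adler--Weiss Markov partition for $A$ \cite{AW}, whose open
rectangles avoid $0$, and such that the image of one rectangle meets another
in a connected set. Lift it to $Y$, and let $y_i$ be the label of the
rectangle containing $T^iy$. Since $T$ is affine, $(y_i)_{i\in\integer}$ is a
stationary finite Markov chain under $dy$. Prescribing
$y_{-\ell},\dots,y_\ell$ defines a \emph{rectangle of level $\ell$}. It is a
flat rectangle with both sides comparable to $\lambda^{-\ell}$. The Markov
property gives a constant $C$ such that:
\begin{equation}\label{markov}
\parbox{0.82\textwidth}{conditioning on all symbols to the left of an
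interval of indices, or on all those to its right, multiplies the probability
of an event depending on that interval by at most $C$.}
\end{equation}

Fix a bi-invariant metric on $G$. For an irreducible unitary representation
$\rho$ of $G$ on $V_\rho$, let $d_\rho$ be its dimension, and let
$\nu=\nu_\rho\ge0$ be such that $-\nu^2$ is the corresponding eigenvalue of
the Laplacian $\Delta_G$. Then $\rho$ is $\nu$-Lipschitz, and Weyl's law gives
\begin{equation}\label{weyl}
\sum_{\nu_\rho\le B}d_\rho^2\le CB^{\dim G}\,,\quad B\ge1\,.
\end{equation}

\subsection{A random family of flows}\label{random}
For each rectangle $R$ of level $\ell\ge1$ choose a smooth
$\psi_R:Y\to[0,1]$, supported in the part of $R$ at distance at least
$\lambda^{-2\ell}/2$ from $\partial R$, equal to $1$ on the part at distance
at least $\lambda^{-2\ell}$, and with
$\|\psi_R\|_{C^i}=O_i(\lambda^{2i\ell})$. Take a smooth $\chi\ge0$ supported
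in $(1/2,1)$ with integral one, and put
$$
\chi_\ell(u)=2^\ell\chi(2^\ell u)\,,\qquad a_\ell=e^{-\ell^2}\,.
$$
Let $\tau_R\in[0,1]$ and $Z_R\in\operatorname{Lie}(G)$ be independent random
variables, indexed by the rectangles of all levels. The $\tau_R$ have a common
density in $C_c^\infty(0,1)$. The $Z_R$ have a common smooth density,
supported in a small ball on which $\exp$ is a diffeomorphism. Viewing $Z_R$
as a vector field on $N$, set
$$
w=1+\sum_{\ell,R}a_\ell\chi_\ell(u)\psi_R(y)\tau_R\,,\qquad
Z=\sum_{\ell,R}a_\ell\chi_\ell(u)\psi_R(y)Z_R\,,
$$
where $R$ runs over the rectangles of level $\ell$. The terms of a given level
have disjoint compact supports, on which $\delta\ge\lambda^{-2\ell}/C$. By
Proposition~\ref{model}, their sum has $C^i(N)$ norm at most
$e^{-\ell^2+O_i(\ell)}$. Hence $w$ and $Z$ are smooth on $N$. The
coefficients of $Z$ are $G$-invariant, so $Z$ preserves $\Omega$. Therefore
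\begin{equation}\label{X}
X=(X_0+Z)/w
\end{equation}
is a smooth vector field preserving the probability $\mu$ proportional to
$w\Omega$.

The flow $\phi_t$ of $X$ returns to $\{u=0\}$ with the map
$(y,\xi)\mapsto(Ty,g(y)\xi)$, after time $r(y)$, where
$$
r=1+\sum_{\ell,R}a_\ell\psi_R\tau_R\,,\qquad
g=g_1g_2g_3\cdots\,,\qquad
g_\ell=\exp\Bigl(a_\ell\sum_{R}\psi_RZ_R\Bigr)\,.
$$
We have $1\le r\le2$, and the gradients of $r$ and $g$ are bounded by a
non-random constant. Put $\widehat T(y,h)=(Ty,g(y)h)$ on $Y\times G$, and fix
$\xi_0\in F$. The map
\begin{equation}\label{factor}
(y,h,t)\mapsto\phi_t\bigl(h\cdot\iota(y,0,\xi_0)\bigr)\,,\quad 0\le t<r(y)\,,
\end{equation}
makes $(\phi_t,\mu)$ a factor of the suspension of $\widehat T$ with roof $r$.

For $s\in\mathbb C$, the \emph{transfer operator} $\LL=\LL_{s,\rho}$ acts on
$f:Y\to V_\rho$ by
$$
(\LL f)(Ty)=m(y)f(y)\,,\qquad m=e^{-sr}\rho(g)\,.
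$$

\subsection{The spaces $\HH_J$ and a Leibniz bound}\label{space}
Let $V$ be a finite-dimensional Hilbert space. Let $\DD\subset L^2(Y,V)$
consist of the functions of finitely many symbols. Write $P_j$ for the
conditional expectation given $(y_i)_{i\le j}$, and $Q_k$ for that given
$(y_i)_{i\ge-k}$. By the Markov property, these projections preserve $\DD$
and commute when $j,k\ge0$. Moreover $E_l:=P_lQ_l$ is the averaging operator
over rectangles of level $l$.

With $C_1$ from Proposition~\ref{model}, put $\sigma=1/(2C_1+2)$ and
$\kappa=\lambda^{\sigma}$. For $J\ge0$ define, on $\DD$,
\begin{align*}
W^u_J&=P_J+\sum_{j>J}\kappa^{j-J}(P_j-P_{j-1})\,,\\
W^s_J&=Q_J+\sum_{k>J}\kappa^{J-k}(Q_k-Q_{k-1})\,,\qquad W_J=W_J^uW_J^s\,.
\end{align*}

\begin{definition}[Anisotropic Sobolev spaces]
For $J\ge1$, the Hilbert space $\HH_J$ is the completion of $\DD$ for the norm
$\|f\|_J=\|W_Jf\|_{L^2}$.
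\end{definition}

Functions in the range of $P_j-P_{j-1}$ oscillate at frequency $\lambda^j$
along unstable leaves, and similarly for $Q_k-Q_{k-1}$ along stable leaves.
So, above frequency $\lambda^J$, the weight $W_J$ has order $\sigma$ in the
unstable direction and order $-\sigma$ in the stable one.

The operators $W^u_J$, $W^s_J$ are positive and simultaneously diagonal.
Comparing eigenvalues gives
\begin{equation}\label{equiv}
\kappa^{J-l}\|f\|_l\le\|f\|_J\le\kappa^{l-J}\|f\|_l\,,\quad l\ge J\,.
\end{equation}
Thus all the $\HH_J$ are one space $\HH$, with equivalent norms. The
projection $E_J$ has finite rank and is orthogonal in $\HH_J$. On its range,
$\|\cdot\|_J$ is the $L^2$ norm. Finally,
$|\langle f,f'\rangle_{L^2}|\le\|f\|_J\|W_J^{-1}f'\|_{L^2}$.

\begin{lemma}[Leibniz bound and test functions]\label{Leibniz}
There is $C$, independent of $J\ge1$ and $V$, with the following properties.

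\noindent(1) If $m:Y\to\operatorname{End}(V)$ is bounded and
$|\nabla m|\le\Lambda$, then
$$
\|mf\|_J\le\bigl(\|m\|_\infty+C\Lambda\lambda^{-J}\bigr)\|f\|_J\,.
$$
(2) If $f:Y\to V$ satisfies $|f|\le1$ and $|\nabla f|\le\delta^{-C_1}$, then
$\|W_J^{\pm1}f\|_{L^2}\le C$.
\end{lemma}

\begin{proof}
(1) Multiplication by a function of $y_{-l},\dots,y_l$ commutes with $P_j$ and
$Q_k$ for $j,k\ge l$, and hence with $W_l$. Its norm on $\HH_l$ is therefore
at most the supremum of the function. By (\ref{equiv}), for $l\ge J$ its norm
on $\HH_J$ is at most $\kappa^{2(l-J)}$ times this supremum. Now write
$m=E_Jm+\sum_{l>J}(E_l-E_{l-1})m$. The term of index $l$ is bounded by
$C\Lambda\lambda^{-l}$, and $\kappa^2<\lambda$.

(2) The rectangles of level $l$ meeting $\{\delta<\lambda^{-2\sigma l}\}$ have
total area $O(\lambda^{-4\sigma l})$. On each of the others, the oscillation
of $f$ is $O(\lambda^{-l+2\sigma C_1l})=O(\lambda^{-2\sigma l})$. So
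$\|f-E_lf\|_{L^2}\le C\kappa^{-2l}$. Since $\|W_J^{\pm1}\|\le\kappa^l$ on the
range of $E_l$, we may sum over $l$.
\end{proof}

In (1), $E_lm\to m$ as operators both on $L^2$ and on $\HH$. In (2),
$E_lf\to f$ in $L^2$, in $\HH$, and in the dual of $\HH$. Consequently, for
$f,f'$ in $\DD$ or as in (2), it does not matter in which of the two spaces
$\langle\LL^nf,f'\rangle$ is computed.

\subsection{Exponential mixing}

\begin{theorem}\label{main}
Let $N$ be as in (a), (b) or (c). Almost surely, the flow of (\ref{X}) is
exponentially mixing for $\mu$. Consequently, every smooth probability volume
on $N$ is preserved by an exponentially mixing $C^\infty$ flow.
\end{theorem}

The second claim follows from the first, because any two smooth probability
volumes on $N$ differ by a diffeomorphism (Moser \cite{Mo}, and Banyaga
\cite{Bn} when there is a boundary). The first claim rests on two lemmas,
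whose proofs occupy \S\ref{proofLY} and \S\ref{proofav}.

Put $\gamma=\kappa^{-1/2}<1$. Fix $\epsilon\in(0,1/2)$ with
$e^{2\epsilon}\le\kappa^{1/4}$ and $16\epsilon\le c_1$, where $c_1$ is the
constant of Lemma~\ref{isolated} (it depends only on $T$).

\begin{lemma}[Lasota--Yorke inequality]\label{LY}
For each $\rho$, the map $s\mapsto\LL_{s,\rho}$ is an entire family of bounded
operators on $\HH$, which tends to zero as $s\to+\infty$. There is a
non-random integer $J_0\ge1$ such that, if $\Re s\ge-\epsilon$ and
$J\ge J_0+\log_\lambda(1+|s|+\nu)$, then
$$
\|\LL\|_J\le\gamma^{-1}\,,\qquad\|\LL(1-E_J)\|_J\le\gamma\,.
$$
\end{lemma}

To a pair $(p,\rho)$ with $p\in\integer$ we attach
\begin{gather*}
B=2+|p|+\nu\,,\qquad J=J_0+\lceil\log_\lambda(2B)\rceil\,,\\
\QQ_p=\{s\mid-\epsilon\le\Re s\le1\,,\ |\Im s-p|\le1/2\}\,.
\end{gather*}
Lemma~\ref{LY} applies with this $J$ to all $s\in\QQ_p$.

\begin{lemma}[Cancellation at low frequencies]\label{average}
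There is $C_0>0$ such that, almost surely, all but finitely many pairs
$(p,\rho)$ satisfy
$$
\|E_J\LL_{s,\rho}^jE_J\|_{L^2}\le1/B\,,\quad\forall s\in\QQ_p\,,\quad
\forall j\in[n/2,n]\,,
$$
where $n=2\lceil C_0\log B\rceil$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main} using Lemmas~\ref{LY} and \ref{average}]
Fix a realisation for which Lemma~\ref{average} holds.

\smallskip
\emph{Step 1: large $B$.} Let $s\in\QQ_p$ and $\KK=\LL(1-E_J)$. Expand
$\LL^n=(\KK+\LL E_J)^n$, and group the terms according to the first and last
occurrences of $E_J$:
\begin{equation}\label{duhamel}
\LL^n=\KK^n+\sum_{i+j+i'=n-1}\KK^i\LL\,(E_J\LL^jE_J)\,\KK^{i'}\,.
\end{equation}
The middle factor has the same norm on $\HH_J$ as on $L^2$. This norm is at
most $e^{2\epsilon j}$ for all $j$, since $T$ preserves area and $r\le2$. It
is at most $1/B$ for $j\ge n/2$ and $B$ large. Hence
$$
\|\LL^n\|_J\le\gamma^n+C/B+Cn^2(\gamma e^{2\epsilon})^{n/2}\,.
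$$
As $\gamma e^{2\epsilon}<1$, we get $\|\LL^n\|_J\le1/2$ on $\QQ_p$ for all but
finitely many $(p,\rho)$. Call these finitely many pairs \emph{exceptional}.
For the others, there is an exponent $\beta_0$, independent of $(p,\rho)$,
with
\begin{equation}\label{resolvent}
\|\LL(1-\LL)^{-1}\|_J\le2\sum_{i=1}^n\gamma^{-i}\le CB^{\beta_0}\,,\quad
s\in\QQ_p\,.
\end{equation}

\emph{Step 2: the suspension of $\widehat T$ is weakly mixing.} For a function
$\Theta$ on $Y\times G$, put $\Theta^\rho(y)=\int\Theta(y,h)\rho(h)\,dh$. We
let $\LL$ act on the columns of this matrix. An eigenfunction of the
suspension flow gives $b\in\real$ and $\Theta\ne0$ with
$\Theta\circ\widehat T=e^{-ibr}\Theta$. Then
$\LL_{ib,\rho}\Theta^\rho=\Theta^\rho$ for all $\rho$.

Suppose that $ib\in\QQ_p$ and that $(p,\rho)$ is not exceptional. By Step 1,
$\langle\LL^jf,f'\rangle\to0$ for $f,f'\in\DD$. Since $\LL$ is unitary on
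$L^2$, it has no nonzero fixed vector there. Thus $\Theta^\rho=0$.

It follows that there is no eigenfunction with $|b|$ large. There is then none
with $b\ne0$, since we may replace $\Theta$ by a large power of
$\Theta/|\Theta|$ (defined as $0$ where $\Theta=0$).

For $b=0$, only finitely many $\rho$ can contribute. The pointwise scalar
product of two fixed vectors of $\LL_{0,\rho}$ is $T$-invariant, hence
constant. So the fixed space of $\LL_{0,\rho}$ has dimension at most $d_\rho$,
and $\widehat T$ has finitely many ergodic components. Right translations by
the connected group $G$ permute them continuously, and so preserve each one.
Each component is thus of the form $Y'\times G$, and $\widehat T$ is ergodic
because $T$ is.

\smallskip
\emph{Step 3: the Laplace transform.} Let $\Phi,\Psi\in C^\infty(N)$ have mean
zero, and set
$$
\mathsf c(t)=\int\Psi\cdot\overline\Phi\circ\phi_t\,d\mu\,,\qquad
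\hat{\mathsf c}(s)=\int_0^\infty e^{-st}\mathsf c(t)\,dt\,.
$$
Lift $\Psi$ by (\ref{factor}), and put
$\Psi_s(y,h)=\int_0^{r(y)}e^{st}\Psi(y,h,t)\,dt$. Do the same for $\Phi$.
Following Pollicott \cite{Po}, split the time integral at the successive
returns to the base. With Plancherel's formula on $G$, this gives, for
$\Re s>0$,
\begin{equation}\label{laplace}
\hat{\mathsf c}(s)=\mathsf e(s)+\frac1{\int r\,dy}\sum_\rho d_\rho
\sum_{j\ge1}\bigl\langle\LL_{s,\rho}^j\Psi_s^\rho,\Phi_{-\bar s}^\rho\bigr\rangle\,.
\end{equation}
Here $\mathsf e(s)$ accounts for the times before the first return. It is
entire, and bounded by $C\|\Phi\|_\infty\|\Psi\|_\infty$ for $|\Re s|\le1$.

The flow and the action of $G$ are smooth on $N$. By (\ref{factor}) and
Proposition~\ref{model}, for every integer $K\ge0$ and $|\Re s|\le1$,
$$
|\Delta_G^K\Psi_s|+\delta^{C_1}|\nabla_y\Delta_G^K\Psi_s|
\le C(K)\|\Psi\|_{C^{2K+1}}\,.
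$$
Lemma~\ref{Leibniz}(2) then gives, uniformly in $J$,
\begin{equation}\label{test}
\|W_J^{\pm1}\Psi_s^\rho\|_{L^2}\le
C(K)\,d_\rho^{1/2}(1+\nu)^{-2K}\|\Psi\|_{C^{2K+1}}\,.
\end{equation}
For other $s$, the same holds with a constant locally bounded in $s$.

By Lemma~\ref{LY}, $1-\LL_{s,\rho}$ is a holomorphic family of Fredholm
operators on $\HH$ for $\Re s>-\epsilon$, and it is invertible for large real
$s$. Its inverse is therefore meromorphic in this half-plane. The inner sum in
(\ref{laplace}) equals
$\langle\LL(1-\LL)^{-1}\Psi_s^\rho,\Phi^\rho_{-\bar s}\rangle$, first for
large real $s$, and then by analytic continuation. Fix $K$ large. By
(\ref{weyl}), (\ref{resolvent}) and (\ref{test}), the sum over $\rho$
converges, and $\hat{\mathsf c}$ extends meromorphically to
$\Re s>-\epsilon$. Its poles can only come from the exceptional pairs.

Choose $\epsilon'\in(0,\epsilon/2)$, independent of $\Phi$ and $\Psi$, so that
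none of the resolvents has a pole with $-\epsilon'\le\Re s<0$. By Step 2, the
spectral measure of the pair $(\Phi,\Psi)$ has no atoms. Hence
$x\,\hat{\mathsf c}(x+ib)\to0$ as $x\downarrow0$, for all real $b$, and
$\hat{\mathsf c}$ has no pole on the imaginary axis. We conclude that
$\hat{\mathsf c}$ is holomorphic near $\{\Re s\ge-\epsilon'\}$, and that
\begin{equation}\label{poly}
|\hat{\mathsf c}(s)|\le
C(1+|s|)^{\beta_0}\|\Phi\|_{C^{2K+1}}\|\Psi\|_{C^{2K+1}}
\end{equation}
if $\Re s=-\epsilon'$, or if $-\epsilon'\le\Re s\le1$ and $|\Im s|$ is large.

\smallskip
\emph{Step 4: conclusion.} Take an integer $q\ge\beta_0+2$. Let $\mathsf p$ be
the polynomial of degree less than $q$ for which
$\mathsf d(t)=\mathsf c(t)-e^{-t}\mathsf p(t)$ vanishes to order $q$ at $0$.
Then $s^q\hat{\mathsf d}(s)$ is the Laplace transform of $\mathsf d^{(q)}$.
Now $\mathsf c^{(q)}$ is the correlation function of $X^q\Phi$ and $\Psi$.
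Applying (\ref{poly}) to this pair gives $\hat{\mathsf d}(s)=O(|s|^{-2})$ in
the same region. We may thus move the contour in the inversion formula from
$\Re s=1$ to $\Re s=-\epsilon'$, and obtain
$$
|\mathsf c(t)|\le Ce^{-\epsilon't}\|\Phi\|_{C^{2K+q+1}}\|\Psi\|_{C^{2K+q+1}}\,.
$$
If $\Phi$ and $\Psi$ are only $C^\alpha$ or $H^1$, mollify them at scale
$e^{-\eta t}$ with $\eta>0$ small, and bound the errors in $L^2$. This proves
(\ref{mix}), and its $H^1$ version.
\end{proof}

\subsection{Proof of the Lasota--Yorke inequality}\label{proofLY}

\begin{proof}[Proof of Lemma~\ref{LY}]
Put $Uf=f\circ T^{-1}$, so that $\LL f=(m\circ T^{-1})\,Uf$. The operator $U$
is unitary on $L^2$ and shifts the symbols. Thus $U^{-1}P_jU=P_{j+1}$ and
$U^{-1}Q_kU=Q_{k-1}$, which gives
$$
U^{-1}W_JU=W^u_{J+1}W^s_{J-1}=\Gamma_JW_J\,,
$$
where
$$
\Gamma_J=\bigl(P_J+\kappa^{-1}(1-P_J)\bigr)
\bigl(Q_{J-1}+\kappa^{-1}(1-Q_{J-1})\bigr)\,.
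$$
The operator $\Gamma_J$ commutes with $W_J$ and $E_J$. It has norm at most
$1$, and norm at most $\kappa^{-1}$ on the kernel of $P_JQ_{J-1}$, which
contains the range of $1-E_J$. Therefore
$$
\|U\|_J\le1\,,\qquad\|U(1-E_J)\|_J\le\kappa^{-1}\,.
$$
For $\Re s\ge-\epsilon$ we have
$\|m\|_\infty\le e^{2\epsilon}\le\kappa^{1/4}$ and
$|\nabla(m\circ T^{-1})|\le C(|s|+\nu)$. By Lemma~\ref{Leibniz}(1),
multiplication by $m\circ T^{-1}$ has norm at most
$\kappa^{1/4}+C\lambda^{-J_0}$ on $\HH_J$. This is at most $\kappa^{1/2}$ if
$J_0$ is large, and both inequalities follow. The remaining claims also follow
from Lemma~\ref{Leibniz}(1), since $m$ is entire in $s$ for the $C^1$ norm,
and tends to zero in this norm as $s\to+\infty$.
\end{proof}

\subsection{Proof of the cancellation estimate}\label{proofav}
Given $j\ge1$, put $\ell=\lceil j^{1/4}\rceil$. Say that a rectangle $R$ of
level $\ell$ is \emph{isolated} for $(y,y')\in Y\times Y$ if it contains none
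of the points $T^ty$ and exactly one of the points $T^ty'$, for $0\le t<j$,
and if $\psi_R=1$ at that point.

\begin{lemma}[Isolated rectangles]\label{isolated}
There is $c_1>0$ such that, for $j$ large, the pairs $(y,y')$ without an
isolated rectangle have measure at most $e^{-c_1j}$.
\end{lemma}

\begin{proof}
Let $L=\lfloor j/(5\ell)\rfloor$ and $t_i=5\ell i$ for $0\le i<L$. The windows
$I_i=[t_i-2\ell,t_i+2\ell]$ are disjoint. Let $R_i$ be the rectangle of level
$\ell$ containing $T^{t_i}y'$. Call a rectangle of level $2\ell$
\emph{marginal} if it comes within $\lambda^{-2\ell}$ of the boundary of the
rectangle of level $\ell$ containing it. The marginal rectangles have total
area $O(\lambda^{-\ell})$.

Let $\mathcal F_i$ be the event that at least one of the following holds:
\begin{enumerate}
\item $T^{t_i}y'$ lies in a marginal rectangle;
\item $T^ty\in R_i$ for some $0\le t<j$;
\item $T^ty'\in R_i$ for some $0\le t<t_i$.
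\end{enumerate}
Let $\mathcal G_i$ be the event that $T^ty'\in R_i$ for some $t_i<t<j$. If
neither event occurs, then $R_i$ is isolated.

Fix $y$. The event $\mathcal F_i$ depends only on the symbols of $y'$ up to
the right end of $I_i$. Condition on the symbols to the left of $I_i$. By
(\ref{markov}), (1) has probability $O(\lambda^{-\ell})$ and (2) has
probability $O(j\lambda^{-2\ell})$. For a given $t<t_i$, (3) means that
$y'_{t_i+k}=y'_{t+k}$ for $|k|\le\ell$. These equations determine $R_i$
recursively from the symbols to the left of $t_i-\ell$. So (3) also has
probability $O(j\lambda^{-2\ell})$. In total, $\mathcal F_i$ has conditional
probability at most $Cj\lambda^{-\ell}$.

Symmetrically, $\mathcal G_i$ depends only on the symbols from the left end of
$I_i$ onwards. Given those to the right of $I_i$, it has probability at most
$Cj\lambda^{-\ell}$.

If there is no isolated rectangle, then at least $L/2$ of the $\mathcal F_i$,
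or at least $L/2$ of the $\mathcal G_i$, occur. By successive conditioning,
this has probability at most $2^{L+1}(Cj\lambda^{-\ell})^{L/2}$. Since
$\log j=o(\ell)$ and $L\ell\sim j/5$, this is exponentially small in $j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{average}]
Put $K_0=2\dim G+9$ and $C_0=2K_0/c_1$. Let $B$ be large, let $j\in[n/2,n]$,
and let $s$ belong to the enlarged box
$$
\QQ_p'=\{s\mid-2\epsilon\le\Re s\le2\,,\ |\Im s-p|\le1\}\,.
$$
Write $m_j(y)=m(T^{j-1}y)\cdots m(y)$, so that $\|m_j\|\le e^{4\epsilon j}$.
Summing over rectangles $R,R'$ of level $J$, the Hilbert--Schmidt norm is
$$
\|E_J\LL^jE_J\|_{HS}^2=\sum_{R,R'}\frac1{|R||R'|}
\Bigl\|\int_{R\cap T^{-j}R'}m_j(y)\,dy\Bigr\|_{HS}^2\,.
$$
The areas $|R|$, $|R'|$ are at least $B^{-2}/C$, and the domains of
integration are disjoint. Expanding the squares and taking the expectation
$\EE$ over the random perturbation, we find
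\begin{equation}\label{HS}
\EE\|E_J\LL^jE_J\|_{HS}^2\le CB^4\iint
\bigl|\EE\tr\bigl(m_j(y)^*m_j(y')\bigr)\bigr|\,dy\,dy'\,.
\end{equation}
The integrand is at most $d_\rho e^{8\epsilon j}$. By Lemma~\ref{isolated},
the pairs without an isolated rectangle contribute to the integral at most
$d_\rho e^{-c_1j/2}\le d_\rho B^{-K_0}$.

Suppose now that $R$ is isolated for $(y,y')$, and put $a=a_\ell$. The
variables $\tau_R$ and $Z_R$ do not occur in $m_j(y)$. They occur in $m_j(y')$
through the single factor $e^{-sa\tau_R}\rho(\exp aZ_R)$. We average this
factor first, with all other variables fixed. Integration by parts gives, for
every $K$,
$$
|\EE\,e^{-sa\tau_R}|\le C(K)(1+a|s|)^{-2K}\,.
$$
The law of $\exp aZ_R$ has a smooth density $\varpi$ on $G$ with
$\|\Delta_G^K\varpi\|_{L^1}\le C(K)a^{-2K}$. Since $\Delta_G\rho=-\nu^2\rho$,
$$
\|\EE\,\rho(\exp aZ_R)\|\le C(K)(1+a\nu)^{-2K}\,.
$$
We have $\ell^2=O(\sqrt{\log B})$, so $a\ge B^{-1/2}$. Also
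$|s|+\nu\ge B/2$. The averaged factor therefore has norm at most $C(K)B^{-K}$,
and the integrand in (\ref{HS}) is at most
$C(K)d_\rho e^{8\epsilon j}B^{-K}$. As
$e^{8\epsilon j}\le CB^{16\epsilon C_0}$, a large choice of $K$ makes this
$O(d_\rho B^{-K_0})$.

By (\ref{weyl}), the left side of (\ref{HS}) is thus $O(B^{4+\dim G-K_0})$ on
$\QQ'_p$. The function $s\mapsto\|E_J\LL^jE_J\|_{HS}^2$ is subharmonic, so its
supremum on $\QQ_p$ is at most a constant times its integral over $\QQ_p'$.
By Markov's inequality, the conclusion of the lemma fails for $(p,\rho)$ with
probability at most
$$
Cn\,B^{6+\dim G-K_0}\le CB^{-\dim G-3}\log B\,.
$$
By (\ref{weyl}), the number of pairs with $B\le x$ is $O(x^{\dim G+1})$. These
probabilities are therefore summable, and the Borel--Cantelli lemma applies.
\end{proof}

\appendix

\section{Smooth models}

We use the following theorem of Hilden, Lozano and Montesinos \cite{HLM}:
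\emph{every closed connected orientable three-manifold is a finite branched
covering of $S^3$, branched over the figure-eight knot.}

\begin{proof}[Proof of Proposition~\ref{model}]
\emph{Step 1: the knot exterior.} Consider the mapping torus of $A$ on
$\torus^2\setminus\{0\}$, with the vector field $\partial_u$. Near the
puncture, write $A^uy=\sqrt{2I}\,(\cos\varphi,\sin\varphi)$ in an orthonormal
eigenbasis of $A$, the expanding vector coming first. Then $(I,\varphi,u)$,
with $\varphi\in\real/2\pi\integer$ and $u\in\real/\integer$, are coordinates
on the end of the mapping torus. With $\beta=\log\lambda$, the flow is
\begin{equation}\label{polar}
\dot I=2\beta I\cos2\varphi\,,\qquad
\dot\varphi=-\beta\sin2\varphi\,,\qquad\dot u=1\,,
\end{equation}
and the volume is a constant multiple of $dI\,d\varphi\,du$. Adding the torus
$\{I=0\}$ gives a compact manifold $E$.

It is classical that $E$ is the exterior of the figure-eight knot, and that
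the circles $\{I=0,\ \varphi=\text{const}\}$ are meridians. We recall why.
This knot is fibred, and its monodromy is the product of two Dehn twists of
opposite signs, along the horizontal and vertical curves of the punctured
torus. The twists can be written $(x,x')\mapsto(x+f(x'),x')$ and
$(x,x')\mapsto(x,x'+f(x))$, where $f(x+1)=f(x)+1$ and $f=0$ near $0$.
Interpolating linearly between $f$ and the identity gives an isotopy, fixing
$0$, from the monodromy to $A$. Its derivative at $0$ is the path
$\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)
\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$, $0\le t\le1$.
These matrices keep the expanding vector of $A$ in the positive quadrant. So
the closed orbit $\{I=0,\ \varphi=0\}$ does not wind with respect to the
meridian, and is isotopic to it.

\smallskip
\emph{Step 2: the covering.} By \cite{HLM}, there is a connected finite
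covering $\widehat E\to E$ such that $M$ is obtained from $\widehat E$ by Dehn
filling along the closed curves which cover meridians. Lift the flow and the
volume to $\widehat E$. Let $Y$ be the preimage of $\{u=0\}$ in the interior
of $\widehat E$, and let $T$ be the return map. The interior of $\widehat E$
is then $Y_T$. Since $\widehat E$ is connected, $T$ permutes the components of
$Y$ transitively. Its first return to a component is an affine map of a
punctured translation surface, with hyperbolic derivative. Such a map is
pseudo-Anosov, and hence ergodic for area \cite{FLP}. Therefore $T$ is
ergodic.

\smallskip
\emph{Step 3: the filling.} Each boundary torus of $\widehat E$ has a collar
$[0,I_0)\times\real^2/\Lambda$, where $\Lambda$ has finite index in
$2\pi\integer\times\integer$. Choose a basis $(0,e)$, $(2\pi a,c)$ of
$\Lambda$, with integers $a,e\ge1$ and $c$. On $\real^2/\Lambda$ we may use
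the coordinates
$$
\varphi\in\real/2\pi a\integer\,,\qquad
\theta=\frac{2\pi u}e-\frac{c\varphi}{ae}\in\real/2\pi\integer\,.
$$
The $\theta$-circles cover meridians. Put $v=\sqrt{2I}\,e^{i\theta}\in\mathbb C$.
Using $(v,\varphi)$ as smooth coordinates collapses these circles at $I=0$.
This performs the required Dehn filling, so the resulting smooth manifold is
diffeomorphic to $M$. Equations (\ref{polar}) become
\begin{equation}\label{neck}
\dot v=\Bigl(\beta\cos2\varphi+\frac{2\pi i}e+\frac{ic\beta}{ae}\sin2\varphi\Bigr)v\,,
\qquad\dot\varphi=-\beta\sin2\varphi\,.
\end{equation}
The volume becomes a constant multiple of $d\varphi$ times the Lebesgue
measure in $v$. So both the vector field and the volume are smooth across
$\{v=0\}$, and the volume is positive there. We have obtained $X_0$ and
$\Omega$ on $M$, and $Y_T$ is the complement of a link. Taking the product
with $F$ gives the model in case (a).

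\smallskip
\emph{Step 4: a linear zero.} Near the point $v=0$, $\varphi=0$ of one of the
solid tori, use the smooth coordinates $x\in\real^3$ given by
$$
x_1+ix_2=v\cos\varphi\;e^{ic\varphi/(ae)}=\sqrt{2I}\cos\varphi\;e^{2\pi iu/e}\,,
\qquad x_3=\tan\varphi\,.
$$
By (\ref{polar}), $x_1+ix_2$ evolves at the constant rate $\beta+2\pi i/e$,
and $\dot x_3=-2\beta x_3$. Thus $\dot x=\mathsf Ax$ for a constant matrix
$\mathsf A$. The Jacobians $\cos^2\varphi$ and $\cos^{-2}\varphi$ cancel, so
the volume is a constant multiple of $dx$.

\smallskip
\emph{Step 5: cases (b) and (c).} Remove the point $x=0$ from $M$, and write
$x=|x|\omega$ with $\omega\in S^2$. In case (b), take the product with $S^k$,
and use near the removed set the coordinates
$$
(\omega,z)\,,\qquad z=|x|^{3/(k+1)}\xi\in\real^{k+1}\setminus\{0\}\,.
$$
Adding $\{z=0\}$ produces
$(M_0\times S^k)\cup(S^2\times D^{k+1})=\partial(M_0\times D^{k+1})$. The flow
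reads
$$
\dot\omega=\mathsf A\omega-\langle\mathsf A\omega,\omega\rangle\omega\,,\qquad
\dot z=\frac3{k+1}\langle\mathsf A\omega,\omega\rangle z\,.
$$
The volume $|x|^2\,d|x|\,d\omega\,d\xi$ is a constant multiple of
$d\omega\,dz$, and $SO(k+1)$ acts linearly on $z$. All three are smooth across
$\{z=0\}$. In case (c), use the same formulas with $k=0$ and $z=|x|^3\ge0$.
This gives $M_0$, with $X_0$ tangent to its boundary $\{z=0\}$.

It remains to bound the derivatives of $\iota^{\pm1}$. Away from the added
sets there is nothing to prove. Near them, $\iota$ and $\iota^{-1}$ are
compositions of smooth changes of coordinates, polar coordinates, and powers
of the radii $|v|$ and $|x|$. We have $|v|\ge\delta(y)/C$, and
$|x|\ge|v|/C$ in the chart of Step 4. Each derivative is therefore bounded by
a constant times a power of $1/\delta(y)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} R. Adler and B. Weiss, \emph{Similarity of automorphisms of the
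torus}, Mem. Amer. Math. Soc. \textbf{98} (1970).

\bibitem{Ba} V. Baladi, \emph{Anisotropic Sobolev spaces and dynamical
transfer operators: $C^\infty$ foliations}, Contemp. Math. \textbf{385}
(2005).

\bibitem{BG} V. Baladi and S. Gou\"ezel, \emph{Good Banach spaces for
piecewise hyperbolic maps via interpolation}, Ann. Inst. H. Poincar\'e Anal.
Non Lin\'eaire \textbf{26} (2009).

\bibitem{Bn} A. Banyaga, \emph{Formes-volume sur les vari\'et\'es \`a bord},
Enseign. Math. \textbf{20} (1974).

\bibitem{BFK} M. Brin, J. Feldman and A. Katok, \emph{Bernoulli
diffeomorphisms and group extensions of dynamical systems with non-zero
characteristic exponents}, Ann. of Math. \textbf{113} (1981).

\bibitem{Do1} D. Dolgopyat, \emph{On decay of correlations in Anosov flows},
Ann. of Math. \textbf{147} (1998).

\bibitem{Do2} D. Dolgopyat, \emph{On mixing properties of compact group
extensions of hyperbolic systems}, Israel J. Math. \textbf{130} (2002).

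\bibitem{ELM} T. Elgindi, K. Liss and J. Mattingly, \emph{Optimal enhanced
dissipation and mixing for a time-periodic, Lipschitz velocity field on
$\torus^2$}, Duke Math. J. \textbf{174} (2025).

\bibitem{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux de
Thurston sur les surfaces}, Ast\'erisque \textbf{66--67} (1979).

\bibitem{Fr} D. Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps},
Topology \textbf{22} (1983).

\bibitem{Go} L. Gossart, \emph{Flat traces for a random partially expanding
map}, Ann. Henri Poincar\'e \textbf{21} (2020).

\bibitem{HLM} H. Hilden, M. Lozano and J. Montesinos, \emph{On knots that are
universal}, Topology \textbf{24} (1985).

\bibitem{HPT} H. Hu, Ya. Pesin and A. Talitskaya, \emph{Every compact manifold
carries a hyperbolic Bernoulli flow}, in: Modern dynamical systems and
applications, Cambridge Univ. Press, 2004.

\bibitem{JZ} N. Jiang and W. Zhang, \emph{A smooth autonomous flow with
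exponential mixing on the three-torus}, arXiv:2610.15717 (2026).

\bibitem{Ka} A. Katok, \emph{Bernoulli diffeomorphisms on surfaces}, Ann. of
Math. \textbf{110} (1979).

\bibitem{KL} A. Katok and J. Lewis, \emph{Global rigidity results for lattice
actions on tori and new examples of volume-preserving actions}, Israel J.
Math. \textbf{93} (1996).

\bibitem{Mo} J. Moser, \emph{On the volume elements on a manifold}, Trans.
Amer. Math. Soc. \textbf{120} (1965).

\bibitem{PSS} Ya. Pesin, S. Senti and F. Shahidi, \emph{Area preserving
surface diffeomorphisms with polynomial decay of correlations are ubiquitous},
preprint (2020).

\bibitem{PT} J. Plante and W. Thurston, \emph{Anosov flows and the fundamental
group}, Topology \textbf{11} (1972).

\bibitem{Po} M. Pollicott, \emph{On the rate of mixing of Axiom A flows},
Invent. Math. \textbf{81} (1985).

\bibitem{Ts} M. Tsujii, \emph{Decay of correlations in suspension semi-flows
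of angle-multiplying maps}, Ergodic Theory Dynam. Systems \textbf{28} (2008).

\bibitem{TZ} M. Tsujii and Z. Zhang, \emph{Smooth mixing Anosov flows in
dimension three are exponentially mixing}, Ann. of Math. \textbf{197} (2023).

\end{thebibliography}

\end{document}
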